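\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ue}{u_{\rm ext}}
\DeclareMathOperator{\sech}{sech}
\begin{document}

\title[Continuation through self-similar blow-up]{Continuation through self-similar blow-up for slightly supercritical gKdV equations with a saturated perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\partial_tu+(u_{xx}+|u|^{p-1}u-\gamma|u|^{q-1}u)_x=0$ for $q>p$ and $p$ slightly larger than $5$. We classify the dynamics near the ground state in $H^1$, uniformly as $\gamma\to0$ and without any decay assumption. The saturation stops self-similar collapse at an explicit scale of order $(\gamma/(p-5))^{(p-1)/(2(q-p))}$, where a soliton is emitted.

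We then determine the limit $\gamma\to0$ beyond the blow-up time. The saturated solutions converge strongly in $L^2$, uniformly for $t\in[0,+\infty)$, to a global weak solution of the supercritical equation. This solution does not depend on $q$, depends continuously on the data, conserves mass and scatters, but never returns to $H^1$. The emitted soliton has vanishing mass, and its energy tends to $-\infty$. The result covers all data of nonpositive energy near the ground state. It solves, for $p$ close to $5$, the supercritical problem left open by Lan.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
For $5<p<q$ and $\gamma\ge0$, we consider real solutions of
\begin{equation}\label{E}\tag{${\rm gKdV}_\gamma$}
\begin{cases}\partial_tu+(u_{xx}+f_\gamma(u))_x=0,\qquad f_\gamma(u)=|u|^{p-1}u-\gamma|u|^{q-1}u,\\ u(0)=u_0\in H^1(\R).\end{cases}
\end{equation}
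The theory of Kenig, Ponce and Vega \cite{KPV} gives a maximal solution $u\in C([0,T),H^1)$, with $u_x\in L^1_{\loc}([0,T),L^\infty)$. It depends continuously on $(u_0,\gamma)$, and its $H^1$ norm blows up if $T<\infty$. It conserves
$$M(u)=\int u^2,\qquad E_\gamma(u)=\int\tfrac12u_x^2-F_\gamma(u),\qquad F_\gamma(u)=\int_0^uf_\gamma .$$
These two laws give $T=\infty$ when $\gamma>0$. Set
$$\alpha=\frac2{p-1},\qquad\sigma=\frac12-\alpha,\qquad m=\alpha(q-p).$$
The rescaled function $\lambda^\alpha u(\lambda^3t,\lambda x)$ solves the equation with $\gamma$ replaced by $\gamma\lambda^{-m}$. So the critical Sobolev index is $\sigma$, which is close to $(p-5)/8$.

For small $\omega$, let $\Q_\omega$ be the even positive decaying solution of $\Q_\omega''-\Q_\omega+f_\omega(\Q_\omega)=0$. The solitons of \eqref{E} are $R_\lambda(x-x_0-\lambda^{-2}t)$, where
$$R_\lambda(x)=\lambda^{-\alpha}\Q_{\gamma\lambda^{-m}}(x/\lambda).$$
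We write $Q=(3\sech^2(2y))^{1/4}$ for the ground state with $p=5$, $\omega=0$.

\subsection{On the saturated problem}
Saturation is a classical way of asking what happens after a dispersive singularity. One solves the regularized equation for all times and lets $\gamma\to0$. Merle \cite{Me} studied this limit for the critical Schr\"odinger equation; see \cite{FK} for other continuations of that equation.

For gKdV with $p=5$, Martel, Merle and Rapha\"el \cite{MMR} classified the flow near $Q$ for data decaying on the right. Recent work on that equation includes \cite{MP,SR}. Under the same decay assumption, Lan \cite{L2} classified the saturated critical flow. In \cite{L3} he showed that it converges locally in $L^2$ after the blow-up time. In that regime the singularity runs off to $x=+\infty$ with the mass of $Q$, and it leaves behind a small $H^1$ function.

\subsection{Results for supercritical gKdV equations}
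For $p$ slightly larger than $5$ and $\gamma=0$, Koch \cite{K} constructed self-similar profiles. Lan \cite{L1} used them to obtain an open set of $H^1$ data that blow up at the self-similar rate. The singularity now forms at a finite point, and the profile at the blow-up time is not in $H^\sigma$.

Both \cite{L2} and \cite{L3} describe the corresponding saturated problem as completely open. The main obstacle is that the radiation has unbounded mass at the scale of the bubble, so the $L^2$ theory of the critical case is not available. It is suggested in \cite{L2} that the Cauchy theory in critical Besov spaces \cite{MR,St} could help. That theory is one ingredient of our proof.

\subsection{Statement of the main results}
Let $g_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley pieces of $g$, and set $\|g\|_B=\sup_NN^\sigma\|g_N\|_2$. For small $\delta>0$, let $\mathcal T_\gamma$ be the set of $u\in H^1$ of the form
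\begin{equation}\label{dec}
u(x)=\frac1{\lambda^\alpha}(\Q_\omega+\ep)\Big(\frac{x-x_0}\lambda\Big),\qquad\omega=\frac\gamma{\lambda^m},\qquad\omega+\|\ep\|_B+\|\ep_y\|_2<\delta,
\end{equation}
where $\ep$ satisfies the two orthogonality conditions \eqref{orth} below. These determine $\lambda$ and $x_0$. We say that a solution in $\mathcal T_\gamma$ \emph{converges to a soliton of scale $\lambda_\infty$} if it is global and, as $t\to+\infty$,
$$\lambda(t)\to\lambda_\infty\in(0,\infty),\qquad x'(t)\to\lambda_\infty^{-2},\qquad\ep(t)\to0\ \text{in }L^\infty_\loc .$$
Set $\delta_0=\delta^8$, $\mathcal A=\{u_0\in H^1:\|u_0-\Q_0\|_{H^1}<\delta_0\}$, and
$$b_*=8\sigma\frac{\|Q\|_2^2}{\|Q\|_1^2},\qquad\omega_*=\frac{2\sigma(q+1)}{q-5}\,\frac{\|Q\|_2^2}{\int Q^{q+1}},\qquad\lambda_*=\exp(-3\sigma^{-2/3}).$$
Throughout, $o(1)$ denotes a quantity tending to $0$ as $p\to5$, uniformly in the data, in $\gamma$ and in time.

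\begin{theorem}[Dynamics in $\mathcal A$]\label{T1}
Let $q>5$. There exist $\delta>0$ and $p^*\in(5,q)$ such that for each $p\in(5,p^*)$ there is $\gamma_0>0$ with the following property. If $0\le\gamma<\gamma_0$ and $u_0\in\mathcal A$, the solution of \eqref{E} has exactly one of the following behaviors.

\noindent{\rm-(Exit):} It leaves $\mathcal T_\gamma$ at some time $t^*<T$.

\noindent{\rm-(Soliton):} It stays in $\mathcal T_\gamma$ and converges to a soliton of scale $\lambda_\infty\ge\lambda_*$.

\noindent{\rm-(Collapse):} It stays in $\mathcal T_\gamma$ on $[0,T)$, and:
\begin{itemize}
\item if $\gamma=0$, then $T<\infty$ and $\lambda^3(t)=3b_*(1+o(1))(T-t)$ for $t$ near $T$;
\item if $\gamma>0$, it converges to a soliton of scale $\lambda_\infty$, with $\gamma\lambda_\infty^{-m}=(1+o(1))\omega_*$.
\end{itemize}
Each regime occurs. The set of pairs $(u_0,\gamma)$ in the (Collapse) regime is open in $\mathcal A\times[0,\gamma_0)$, and it contains $(u_0,0)$ whenever $E_0(u_0)\le0$.
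\end{theorem}

Let $\mathcal C\subset\mathcal A$ be the open set of data in the (Collapse) regime for $\gamma=0$. These are exactly the data in $\mathcal A$ whose solution blows up in finite time without leaving $\mathcal T_0$. Our main result is the following.

\begin{theorem}[Continuation after blow-up]\label{T2}
Let $p\in(5,p^*)$ and $u_0\in\mathcal C$. Let $u$ be the solution for $\gamma=0$, with blow-up time $T$, and let $u_\gamma$ be the solution for $\gamma>0$.
\begin{enumerate}
\item As $t\to T$, $u(t)\to u^*$ in $L^2$, and $\|u^*\|_B$ is small. Let $\ue=u$ on $[0,T)$. On $[T,\infty)$, let $\ue$ be the unique small solution with $\gamma=0$ and $\ue(T)=u^*$ given by Proposition \ref{small}. Then $\ue\in C([0,\infty),L^2)$ solves $({\rm gKdV}_0)$ in the sense of distributions, conserves mass, and scatters in $L^2$.
\item We have
$$\lim_{\gamma\to0}\ \sup_{t\ge0}\|u_\gamma(t)-\ue(t)\|_{L^2(\R)}=0 .$$
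The map $u_0\mapsto\ue$ is continuous from $\mathcal C$ to $L^\infty([0,\infty),L^2)$.
\item For every $t\ge T$, $\ue(t)\notin H^\sigma$, and hence $\|u_\gamma(t)\|_{H^1}\to\infty$ as $\gamma\to0$. The soliton to which $u_\gamma$ converges satisfies $M(R_{\lambda_\infty})\to0$ and $E_\gamma(R_{\lambda_\infty})\to-\infty$ as $\gamma\to0$.
\end{enumerate}
\end{theorem}

\noindent{\it Comments on Theorems \ref{T1} and \ref{T2}:}

{\it 1. Comparison with the critical case.} Theorem \ref{T2} answers, in the supercritical setting, the four questions of \cite{L3}: compactness, uniqueness, stability of the singularity and continuity. The possibility of a loss of information is raised there, and it does not occur. Unlike for $p=5$, no mass is lost, and the convergence is global in space and time.

{\it 2. The set $\mathcal C$.} Up to scaling and translation, $\mathcal C$ contains the open set of \cite{L1}. Indeed, along those solutions $\|\ep_y\|_2=o(1)$ and $\lambda$ decreases to $0$ up to a factor $1+o(1)$. Conservation of mass then keeps them in $\mathcal T_0$ until $\lambda<\lambda_*$, which is our criterion for (Collapse). The constant $b_*$ agrees with Koch's. The proofs below use neither Koch's profiles nor the theorem of \cite{L1}.

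{\it 3. Irreversibility.} Proposition \ref{small} also solves the equation backward from $u^*$. The solution so obtained is never in $H^\sigma$, so it differs from $u$. Thus two distinct mass-conserving weak solutions in $C_tL^2$ coincide from time $T$ on.

{\it 4. Scope.} We need $p$ close to $5$, and we do not follow solutions after (Exit). The Schr\"odinger problem also raised in \cite{L2} is not treated here.

\subsection{Notation}
Implicit constants depend only on $q$, unless a subscript indicates otherwise. We fix $\delta$ first and then take $p-5$ small. We write $(\cdot,\cdot)$ for the $L^2$ product, and
\begin{gather*}
\Lambda g=\alpha g+yg',\qquad\Lambda_0g=\tfrac12g+yg',\qquad|g|_\loc^2=\int g^2\sech(y/2),\\
L=-\partial_y^2+1-5Q^4,\qquad L_\omega=-\partial_y^2+1-f_\omega'(\Q_\omega).
\end{gather*}
A constant $\vartheta\in(0,10^{-3})$ is fixed in Lemma \ref{lin}. We set $H^k_\vartheta=e^{-\vartheta y/2}H^k$, $L^2_\vartheta=H^0_\vartheta$ and $\|g\|_\vartheta^2=\int e^{\vartheta y}g^2$.

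\subsection{Outline of the proof}
\subsubsection{Entering the collapse}
Through the first $\sigma^{-2/3}$ scales, the rescaled mass hardly changes, and a flux estimate gives $\int|\ep|_\loc^2\,ds\lesssim1$. By the pigeonhole principle, there is a long range of scales on which $\ep$ is locally very small. This replaces the decay assumption of \cite{MMR,L2}.

\subsubsection{Arrest}
From then on, $\beta=(\ep,\Q_\omega)$ governs the dynamics. We find $\lambda_s/\lambda\approx-\beta/k_0$, for a constant $k_0>0$, and $\beta\approx E_\omega(\Q_\omega)$. So the collapse stops near the soliton of zero energy, $\omega\approx\omega_*$. The radiation stays small in $B$, because each frequency freezes once the bubble has passed below it.

\subsubsection{Escape of the soliton}
The soliton must now cross a background whose mass is arbitrarily large compared with its own, and we must show that it does not absorb this mass. We subtract a small exact solution, following Mizumachi \cite{Mi,MT}, and estimate the remainder in the weighted spaces of Pego and Weinstein \cite{PW}. An adiabatic invariant for a soliton on a nearly constant background then controls the scale for all times.

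\subsubsection{Passing to the limit}
Away from the soliton, $u_\gamma$ solves the equation with a small forcing term carried by a fast curve. Local smoothing along that curve, as in \cite{Tao,KM}, and perturbation theory in $B$ identify the limit.

\section{Ground states and decomposition of the flow}
\subsection{Structure of the linearized operator}
\begin{lemma}[\cite{MM,MMR}]\label{known}
\begin{enumerate}
\item $\ker L=\R Q'$ and $L\Lambda_0Q=-2Q$.
\item There is a smooth bounded function $P$, with $P'$ exponentially decaying, such that $(LP)'=\Lambda_0Q$, $P(+\infty)=0$ and $P(-\infty)=\frac12\int Q$. Moreover,
\begin{equation}\label{P}
k_0:=(P,Q)=\tfrac1{16}\|Q\|_1^2,\qquad(P,\Lambda_0Q)+10(Q^3P^2,Q')=-2k_0 .
\end{equation}
\item For $v\in H^1$, each of the forms $(Lv,v)$ and
$$\mathcal H(v)=\int3v_y^2+v^2-5Q^4v^2+20yQ'Q^3v^2$$
is at least $c\|v\|_{H^1}^2-C[(v,Q)^2+(v,\Lambda_0Q)^2+(v,y\Lambda_0Q)^2]$.
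\end{enumerate}
\end{lemma}
See \cite[Lemma 2.1, Proposition 2.2, Lemma 3.4]{MMR}. The bound on $\mathcal H$ comes from \cite{MM}. The last identity in \eqref{P} is obtained by pairing $(LP)'=\Lambda_0Q$ with $P$.

The matrix of scalar products of $\Lambda_0Q,Q',P$ with $Q,\Lambda_0Q,y\Lambda_0Q$ is invertible. We can therefore write
$$v=\Pi v+\pi_1(v)\Lambda_0Q+\pi_2(v)Q'+\pi_3(v)P,\qquad\Pi v\perp Q,\ \Lambda_0Q,\ y\Lambda_0Q .$$
Each $\pi_j$ is the scalar product with a combination of $Q,\Lambda_0Q,y\Lambda_0Q$. In particular $\pi_3(v)=(v,Q)/k_0$, so that $\pi_3((Lv)_y)=0$.

Apply the implicit function theorem to $v=(1-\partial_y^2)^{-1}f_\omega(v)$, among even continuous functions that are $O(e^{-19|y|/20})$. It shows that $\Q_\omega$ is a $C^2$ function of $(p,\omega)$ near $(5,0)$. All the localized profiles below, and the derivatives of them that we use, are $O(e^{-9|y|/10})$. Set
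$$Y_\omega=\Lambda\Q_\omega+m\omega\partial_\omega\Q_\omega,\qquad\kappa(\omega)=(Y_\omega,\Q_\omega),\qquad e(\omega)=E_\omega(\Q_\omega).$$
Then $\lambda\partial_\lambda R_\lambda=-\lambda^{-\alpha}Y_\omega(\cdot/\lambda)$. Differentiating $M(R_\lambda)$ and $E_\gamma(R_\lambda)=\lambda^{2\sigma-2}e(\omega)$ gives
\begin{equation}\label{kappa}
\lambda\partial_\lambda M(R_\lambda)=-2\lambda^{2\sigma}\kappa,\qquad\kappa=-(2-2\sigma)e-m\omega e'.
\end{equation}
In particular $(2-2\sigma)e(0)=-\kappa(0)=\sigma\|\Q_0\|_2^2$. At $(p,\omega)=(5,0)$ we have $L\partial_\omega\Q_\omega=-Q^q$. Hence $(Q,\partial_\omega\Q_\omega)=\frac12(\Lambda_0Q,Q^q)$, and
$$e'(0)=\frac1{q+1}\int Q^{q+1}-\frac12(\Lambda_0Q,Q^q)=-c_1,\qquad c_1=\frac{q-5}{4(q+1)}\int Q^{q+1}.$$
Consequently, for $0\le\omega\le2\omega_*$,
\begin{equation}\label{e}
e(\omega)=c_1(\omega_*-\omega)+O(\sigma^2),\qquad\kappa(\omega)=-2e(\omega)+mc_1\omega+O(\sigma^2).
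\end{equation}

\subsection{Inequalities in the critical space}
\begin{lemma}\label{GN}
Let $g\in H^1$, $-\infty\le y_0<\infty$ and $D^2=\int_{y_0}^\infty g_y^2$. Then
\begin{equation}\label{gn}
\|g\|_{L^\infty(y_0,\infty)}^{(p+3)/2}\lesssim\|g\|_B^{(p-1)/2}D^2,\qquad\int_{y_0}^\infty|g|^{p+1}\lesssim\|g\|_B^{p-1}D^2 .
\end{equation}
If $\|g\|_B+\|g_y\|_2\le1$, then $\|g\|_p^p\lesssim\|g_y\|_2^{3/2}$. If $\chi_+$ is nondecreasing from $0$ to $1$, then $\|\chi_+g\|_B\lesssim\|g\|_B$.
\end{lemma}
\begin{proof}
A smooth average of $g$ over $(y,y+r)$ is bounded by
$$C\|g\|_B\sum_NN^\alpha(1+Nr)^{-2}\lesssim r^{-\alpha}\|g\|_B .$$
For $y>y_0$, this average differs from $g(y)$ by at most $r^{1/2}D$. It also differs from $g(y)$ by at most $Cr$ times the maximal function of $g_y\mathbf 1_{(y_0,\infty)}$. Optimizing in $r$, as in \cite{He}, gives \eqref{gn}.

For the $L^p$ bound, sum $\|g_N\|_p\lesssim N^{1/2-1/p}\min(N^{-\sigma},\|g_y\|_2/N)$. The resulting exponent of $\|g_y\|_2$ is $(\frac32-\sigma)/(1-\sigma)\ge\frac32$.

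Finally, $\chi_+$ is an average of Heaviside functions. These are bounded multipliers on $\dot H^{\pm1/4}$, and we interpolate.
\end{proof}

\subsection{Geometrical decomposition and modulation equations}
The conditions in \eqref{dec} are
\begin{equation}\label{orth}
\pi_1(\ep)=\pi_2(\ep)=0 .
\end{equation}
By \eqref{gn}, $\|\ep\|_\infty\lesssim\delta$. The implicit function theorem shows, as usual, that $\mathcal T_\gamma$ is open in $H^1$. It also shows that the parameters are unique, depend continuously on $(u,\gamma)$, and are $C^1$ along solutions. Moreover, $\mathcal T_\gamma$ contains every function of the form \eqref{dec} with $\delta$ replaced by $\delta/C$, whether or not \eqref{orth} holds.

Along a solution in $\mathcal T_\gamma$, let $ds=\lambda^{-3}dt$, and set
$$\ell=\frac{\lambda_s}\lambda,\quad\xi=\frac{x_s}\lambda-1,\quad b=\pi_3(\ep),\quad\beta=(\ep,\Q_\omega),\quad n=|\ep|_\loc .$$
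Write
\begin{align*}
N(\ep)&=f_\omega(\Q_\omega+\ep)-f_\omega(\Q_\omega)-f_\omega'(\Q_\omega)\ep,\\
H(\ep)&=F_\omega(\Q_\omega+\ep)-F_\omega(\Q_\omega)-f_\omega(\Q_\omega)\ep .
\end{align*}
The equation becomes
\begin{align}
\ep_s&=(L_\omega\ep-N(\ep))_y+\ell(Y_\omega+\Lambda\ep)+\xi(\Q_\omega+\ep)_y\label{eq}\\
&=(L\ep)_y+\ell\Lambda_0Q+\xi Q'+g,\nonumber
\end{align}
where
$$g=((L_\omega-L)\ep-N(\ep))_y+\ell(Y_\omega-\Lambda_0Q+\Lambda\ep)+\xi(\Q_\omega-Q+\ep)_y .$$
Apply $\pi_1,\pi_2,\pi_3$ and use $(LP)'=\Lambda_0Q$. With $\delta'=\sigma+\omega+\|\ep\|_\infty$, we get
\begin{equation}\label{mod}
|\ell|+|\xi|\lesssim n,\qquad|\ell+b|+|\xi|\lesssim|\ep-bP|_\loc+\delta'n,\qquad|b_s|\lesssim\delta'n .
\end{equation}
Pairing \eqref{eq} with $\Q_\omega$, and using $\Lambda^*=-\Lambda-2\sigma$ and $\omega_s=-m\ell\omega$, gives
\begin{equation}\label{beta}
\beta_s=\ell\big[\kappa-(\ep,Y_\omega)-2\sigma\beta\big]-\xi(\ep,\Q_\omega')+(N(\ep),\Q_\omega')=\kappa\ell+O(n^2).
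\end{equation}
The conservation laws read
\begin{align}
\lambda^{-2\sigma}M(u_0)&=\|\Q_\omega\|_2^2+2\beta+\|\ep\|_2^2,\label{mass}\\
\lambda^{2-2\sigma}E_\gamma(u_0)&=e(\omega)-\beta+\tfrac12\|\ep_y\|_2^2-\textstyle\int H(\ep)\label{en}\\
&=e(\omega)-\beta+(\tfrac12+O(\delta))\|\ep_y\|_2^2+O(n^2),\nonumber
\end{align}
where the last line uses \eqref{gn}.

We require $\gamma_0(\sigma^{10}\lambda_*)^{-m}\le\sigma^2$. Since $(\sigma^{10}\lambda_*)^{-2\sigma}=1+o(1)$, \eqref{mass} gives
\begin{equation}\label{L2}
\lambda\ge\sigma^{10}\lambda_*\ \Longrightarrow\ \omega\le\sigma^2,\quad\lambda^{2\sigma}\approx1,\quad\|\ep\|_2^2+2\beta\le C\delta_0 .
\end{equation}

\section{Monotonicity formulas}
\subsection{Decay in weighted spaces}
\begin{lemma}\label{lin}
For $\vartheta$ small, there is $c>0$ with the following property. Let $v\in C([s_0,s],L^2_\vartheta)$ solve $v_s=(Lv)_y+\mu_1\Lambda_0Q+\mu_2Q'+g$, with $\mu_1,\mu_2$ bounded and $g$ bounded in $H^{-1}_\vartheta$. Then, with $K(s)=s^{-1/2}e^{-cs}$,
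$$\|\Pi v(s)\|_\vartheta\lesssim e^{-c(s-s_0)}\|\Pi v(s_0)\|_\vartheta+\int_{s_0}^sK(s-s')\|g(s')\|_{H^{-1}_\vartheta}\,ds' .$$
\end{lemma}
\begin{proof}
The span of $\Lambda_0Q,Q',P$ is invariant under $\partial_yL$. Hence $(\Pi v)_s=\Pi\partial_yL\Pi v+\Pi g$.

After conjugation by $e^{\vartheta y/2}$, the symbol of $-\partial_y^3+\partial_y$ at frequency $k$ has real part at most $-\frac32\vartheta k^2$. The remaining part of $\Pi\partial_yL$ is bounded from $H^j_\vartheta$ to $H^{j-1}_\vartheta$. By Volterra iteration, $\Pi\partial_yL$ generates a semigroup on each $H^j_\vartheta$, which gains one derivative at the cost $s^{-1/2}$ for $s\le1$.

It therefore suffices to prove exponential decay in $H^1_\vartheta$ for smooth solutions of $v_s=\Pi(Lv)_y$ with $v=\Pi v$. In this part of the proof, constants are independent of $\vartheta$. We use a linear version of the functional of \cite{MMR}.

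Let $\theta=e^{\vartheta y}$ and $\psi=\psi_0(\vartheta y)$, where $\psi_0$ is smooth and nondecreasing, equals $1$ on $[-1,1]$, and equals $e^y$ for $|y|\ge2$. Set
$$\mathcal F=\int\theta v^2+\psi(v_y^2-5Q^4v^2).$$
Apply Lemma \ref{known}(3) to $\min(\theta,\psi)^{1/2}v$, whose three scalar products are $O(\vartheta)\|v\|_\vartheta$. This gives $\mathcal F\approx\|v\|_{H^1_\vartheta}^2$.

After integration by parts, the contribution of $(Lv)_y$ to $\mathcal F_s$ is
\begin{multline*}
-\int\psi'(3v_{yy}^2+v_y^2)-\int\theta'(3v_y^2+v^2-5Q^4v^2)\\
-20\int(\theta-\psi)Q^3Q'v^2+O(\vartheta^2)\|v\|_{H^1_\vartheta}^2 .
\end{multline*}
The error contains the terms with $\theta'''$ or $\psi'''$, and those in which a derivative of $\psi$ multiplies $Q^4$ or its derivatives. Since $(\theta-\psi)Q^3Q'=\vartheta\theta yQ^3Q'+O(\vartheta^2\theta)$, this contribution is at most
$$-\vartheta\mathcal H(\theta^{1/2}v)+O(\vartheta^2)\|v\|_{H^1_\vartheta}^2 .$$

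The projection adds terms $\mu Y$ to $v_s$, with $Y\in\{\Lambda_0Q,Q'\}$ and $|\mu|\lesssim\|v\|_\vartheta$. Each of them contributes
$$2\mu\big[(LY,v)+\vartheta(yY,v)\big]+O(\vartheta^2)\|v\|_{H^1_\vartheta}^2 .$$
The bracket vanishes, because $LY$ and $yY$ lie in the span of $Q,\Lambda_0Q,y\Lambda_0Q$. Hence $\mathcal F_s\le-c\vartheta\mathcal F$.
\end{proof}

We now localize this estimate. For $A\ge10$, let $\chi$ be an even cut-off, nonincreasing in $|y|$, equal to $1$ on $[-A,A]$, supported in $[-A-1,A+1]$, and with derivatives bounded independently of $A$. Set
$$\N=\|\Pi(\chi\ep)\|_\vartheta,\qquad\mathcal B^2=\int_{A<|y|<A+1}e^{\vartheta y}(\ep_y^2+\ep^2)+\int_{|y|>A}\ep^2\sech(y/2).$$

\begin{lemma}\label{local}
We have
\begin{equation}\label{nb}
n+\|\chi\ep\|_\vartheta\lesssim|b|+\N+\mathcal B,\qquad|\ep-bP|_\loc\lesssim\N+\mathcal B .
\end{equation}
If $A\delta'+e^{-A/2}\le\nu\le1$ on $[s_0,s]$, then
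\begin{equation}\label{duh}
\N(s)\lesssim e^{-c(s-s_0)}\N(s_0)+\int_{s_0}^sK(s-s')\big[\nu(|b|+\N)+\mathcal B\big](s')\,ds' .
\end{equation}
\end{lemma}
\begin{proof}
Since $\pi_j(\chi\ep)=\pi_j(\ep)+O(\mathcal B)$, \eqref{nb} follows from \eqref{orth}. The function $\chi\ep$ solves the equation of Lemma \ref{lin}, with source
$$\chi g+[\chi,\partial_yL]\ep+(\chi-1)(\ell\Lambda_0Q+\xi Q').$$
In $H^{-1}_\vartheta$, the commutator is $O(\mathcal B)$ and the last term is $O(e^{-A/2}n)$. Since $|\ell|+|\xi|\lesssim n\lesssim\|\ep\|_\infty$ and $|y|\lesssim A$ on the support of $\chi$, the first term is $O(\nu(\|\chi\ep\|_\vartheta+n)+\mathcal B)$.
\end{proof}

\subsection{Flux of mass}
\begin{proposition}\label{flux}
In $\mathcal T_\gamma$ we have $|(n^2)_s|\lesssim1$. If $u\in\mathcal T_\gamma$ and $\lambda\ge\lambda_*$ on $[0,s]$, then for all large $A$,
$$\int_0^sn^2\,ds'\lesssim1,\qquad\int_0^s\!\int_{A/2}^{3A}\ep^2\,dy\,ds'\lesssim A^3 .$$
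\end{proposition}
\begin{proof}
For a smooth bounded weight $\varphi$ with exponentially decaying derivatives, \eqref{eq} gives
\begin{align*}
\lambda^{-2\sigma}\Big(\lambda^{2\sigma}\!\int\varphi\ep^2\Big)_s={}&-\int\varphi'\big(3\ep_y^2+(1+\xi+\ell y)\ep^2\big)+\int\varphi'''\ep^2\\
&+2\int\varphi\big[\ep(\ell Y_\omega+\xi\Q_\omega')-\Q_\omega'N(\ep)\big]\\
&+2\int\varphi'\big[\ep(f_\omega(\Q_\omega+\ep)-f_\omega(\Q_\omega))-H(\ep)\big].
\end{align*}
The choice $\varphi=\sech(y/2)$ proves the first claim.

Now take $\varphi$ odd, with $\varphi'=\sech\frac{y-A}2+\sech\frac{y+A}2$, and set $\mathcal K^2=\int\varphi'(\ep_y^2+\ep^2)$. Then $|\varphi'''|\le\varphi'/4$ and $|\varphi|+\varphi'\lesssim e^{(|y|-A)/3}$. So the last two lines are $O(e^{-A/3}n^2+\delta\mathcal K^2)$. By \eqref{L2} we have $\|\ep\|_2^2\lesssim\delta$, whence
$$|\ell|\int|y|\varphi'\ep^2\lesssim nA\|\ep\|_2\,\mathcal K\lesssim A\delta^{1/2}n\mathcal K .$$
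Integrating in time and using $\lambda^{2\sigma}\approx1$, we obtain
\begin{equation}\label{K}
\int_0^s\mathcal K^2\lesssim1+(e^{-A/3}+A^2\delta)\int_0^sn^2 .
\end{equation}

Next, $\mathcal B\lesssim e^{\vartheta A}\mathcal K$. On $[-A,-A+1]$ we have $P\gtrsim1$ and $bP=\ep-\Pi(\chi\ep)+O(\mathcal B)$. Therefore $|b|\lesssim e^{\vartheta A}(\mathcal K+\N)$. Fix $A$ large and then $\delta$ small, so that $\nu e^{\vartheta A}\ll1$ in \eqref{duh}. Young's inequality and \eqref{nb} give
$$\|\N\|_{L^2_s}\lesssim e^{\vartheta A}(1+\|\mathcal K\|_{L^2_s}),\qquad\|n\|_{L^2_s}\lesssim e^{2\vartheta A}(1+\|\mathcal K\|_{L^2_s}).$$
Since $4\vartheta<\frac13$, this and \eqref{K} imply $\int n^2\lesssim1$. The last claim follows by summing \eqref{K} over centers in $[A/2,3A]$ at unit distance from each other.
\end{proof}

\subsection{Energy on the right}
The next lemma is a version of the energy monotonicity used in \cite[Section 4]{L1}. Let
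$$U=\Q_\omega+\ep,\qquad\Theta(y)=\int_{-\infty}^y\sech\frac{y'-A}2\,dy',$$
and
$$\mathcal I=e^{-A/4}+\int\Theta\big(\tfrac12U_y^2-F_\omega(U)\big).$$

\begin{lemma}\label{right}
For large $A$, $\mathcal I\approx e^{-A/4}+\int\Theta\ep_y^2$. As long as $An$ is small enough,
$$\mathcal I_s\le\Big[(2-2\sigma)\ell+C\int_{A/2}^{3A}\ep^2\Big]\mathcal I+Ce^{-A/4}.$$
\end{lemma}
\begin{proof}
Let $J=\int\Theta\ep_y^2$. Since $\Theta$ is increasing, \eqref{gn} gives
$$\int\Theta|\ep|^{p+1}\lesssim\delta J,\qquad\Theta|\ep|^{(p+3)/2}\lesssim J .$$
The terms of $\mathcal I$ involving $\Q_\omega$ are $O(e^{-A/2})$. This proves the first claim.

For $I=\mathcal I-e^{-A/4}$, the local energy identity is
\begin{align*}
I_s-(2-2\sigma)\ell I={}&-\int\Theta'\big[\tfrac12(U_{yy}+f_\omega(U))^2+U_{yy}^2\big]+\int\big(\Theta'f_\omega'(U)+\tfrac12\Theta'''\big)U_y^2\\
&-\int\Theta'(1+\xi+\ell y)\big(\tfrac12U_y^2-F_\omega(U)\big).
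\end{align*}
We discard the first integral; the resulting inequality extends to $H^1$ solutions by density. Outside $[A/2,3A]$, the other integrals are $O(e^{-A/4})$. On $[A/2,3A]$, the quantities $f_\omega'(U)$, $\xi$ and $\ell y$ are small, and $|\Theta'''|\le\Theta'/4$. So the coefficient of $U_y^2$ is negative there. Finally, on that interval,
$$\Theta'|F_\omega(U)|\lesssim\Theta|\ep|^{p+1}+e^{-A}\lesssim J\ep^2+e^{-A}.\qedhere$$
\end{proof}

\section{Perturbation theory in the critical space}
Well-posedness for small data in $B$ is due to Molinet--Ribaud \cite{MR} and Strunk \cite{St}. We need constants that are uniform in $p$ and $\gamma$, and stability at the $L^2$ level, so we give a proof.

Let $W(t)=e^{-t\partial_x^3}$. For a continuous function $z$ from an interval to $L^2$, let $\|z\|_{V^\rho}$ be $\sup_t\|z(t)\|_2$ plus the $\rho$-variation of $W(-t)z(t)$ in $L^2$. Set
$$V=V^{9/4},\qquad\|z\|_\X=\sup_NN^\sigma\|z_N\|_V .$$
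We use the embedding $V^\rho\subset U^{\rho'}$, $\rho<\rho'$, of \cite{HHK}. It shows that an estimate for free solutions, in a weighted mixed Lebesgue norm with both exponents larger than $\rho$, extends to $V^\rho$.

By \cite{KPV},
$$\|\partial_xW\phi\|_{L^\infty_xL^2_t}+\||\partial_x|^{-1/4}W\phi\|_{L^4_xL^\infty_t}\lesssim\|\phi\|_2 .$$
Interpolation and Bernstein's inequality then give
\begin{equation}\label{str}
\|z_N\|_{L^r_xL^{\tilde r}_t}\lesssim N^{\frac12-\frac1r-\frac3{\tilde r}}\|z_N\|_V,\qquad\frac2r+\frac1{\tilde r}\le\frac12,\quad\tilde r\ge\frac52 .
\end{equation}

Let $x(t)$ be a curve with $x'\ge\frac12$, and center the local norms at $x(t)$. Kato's identity \cite{Ka}, with a weight whose derivative is $\sech\frac{x-x(t)}2$, yields
\begin{equation}\label{kato}
\int\big(|z|_\loc^2+|z_x|_\loc^2\big)dt\lesssim\|z\|_{V^{5/3}}^2 .
\end{equation}
The dual of the estimate for free solutions, applied on each interval of a partition, yields
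\begin{equation}\label{dual}
\Big\|\int_{t_0}^tW(t-t')(G_0+\partial_xG_1)\,dt'\Big\|_{V^2}^2\lesssim\iint(G_0^2+G_1^2)\cosh\frac{x-x(t)}2 .
\end{equation}

Multiplying the saturating term by a smooth cut-off in $\gamma^{1/(q-p)}u$, we obtain functions $\tilde f_\gamma$ that equal $f_\gamma$ where $\gamma|u|^{q-p}\le1$. They satisfy
$$|(\tilde f_\gamma-f_0)^{(j)}(u)|\lesssim\min(1,\gamma|u|^{q-p})|u|^{p-j},\qquad0\le j\le3 .$$
Let $\mathcal DG=\int_{t_0}^tW(t-t')\partial_xG\,dt'$ and $\langle M:N\rangle=\min(M/N,N/M)$.

\begin{lemma}\label{nl}
Suppose that $z,z'\in L^\infty_tL^2$ and $\|z\|_\X+\|z'\|_\X\le\eta$. Then $\tilde f_\gamma(z)\in L^1_\loc$, and
$$\big\|\big(\mathcal D(\tilde f_\gamma(z)-\tilde f_\gamma(z'))\big)_N\big\|_{V^{5/3}}\lesssim\eta^{p-1}\sum_M\langle M:N\rangle^{1/8}\|z_M-z_M'\|_V .$$
If $\sum_M\|z_M\|_V^2<\infty$, then $\sup_N\|(\mathcal D(\tilde f_\gamma(z)-f_0(z)))_N\|_V\to0$ as $\gamma\to0$.
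\end{lemma}
\begin{proof}
Write $k=p-1$, $\zeta=z-z'$ and $A_M=\int_0^1\tilde f_\gamma'(z'_{\le M}+\theta\zeta_{\le M})\,d\theta$. Telescoping gives
$$\tilde f_\gamma(z)-\tilde f_\gamma(z')=\sum_MG_M,\qquad G_M=\zeta_MA_M+\zeta_{\le M/2}(A_M-A_{M/2}).$$
Let $Z_M$ be the sum of the moduli of $z_{\le M},z_{\le M/2},z'_{\le M},z'_{\le M/2}$. Then
$$|A_M|\lesssim Z_M^k,\qquad|A_M-A_{M/2}|\lesssim Z_M^{k-1}(|z_M|+|z_M'|).$$
In each product, place the factor of frequency $M$ in $L^{20}_xL^{5/2}_t$, and the other factors in $L^{10k/9}_xL^{5k}_t$. By \eqref{str}, these two norms cost $M^{-3/4}$ and $M^{\sigma+1/(2k)}$ at frequency $M$. In particular, the second norm of $Z_M$ is $O(\eta M^{1/(2k)})$. A derivative costs at most one more factor $M$. Since $\sigma+\frac1{2k}\ge\frac18$, we obtain
$$\big\||G_M|+M^{-1}|\partial_xG_M|\big\|_{L^{20/19}_xL^{5/3}_t}\lesssim\eta^kM^{-1/4}\sum_{M'\le M}(M'/M)^{1/8}\|\zeta_{M'}\|_V .$$

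With $z'=0$, this shows that the terms with $M>1$ are summable in $L^1_\loc$. Moreover, $\tilde f_\gamma(z_{\le M})\to0$ uniformly as $M\to0$. This justifies the telescoping.

Apply the dual of the $L^{20}_xL^{5/2}_t$ estimate on each interval of a partition, and then Minkowski's inequality, using $\frac{20}{19}\le\frac53$. This gives
$$\|(\mathcal DG)_N\|_{V^{5/3}}\lesssim N^{1/4}\|G_N\|_{L^{20/19}_xL^{5/3}_t}.$$
So $G_M$ contributes to frequency $N$ with a gain $\langle M:N\rangle^{1/4}$, and the first claim follows.

For $\tilde f_\gamma-f_0$, the bound $|z_{\le M}|\lesssim M^\alpha$ gives an extra factor $\min(1,\gamma M^m)$ in the estimate of $G_M$. The second claim then follows by dominated convergence in $\ell^2$.
\end{proof}

We will use the following observation. Suppose that $z\in C(I,H^1)$ and that $(\partial_t+\partial_x^3)z$ is bounded in $L^2$ on a compact interval $I$. Interpolating between $V^1$ and $L^\infty_t$, we see that the $\frac94$-variation of $W(-t)z_N$ on $I'\subset I$ is
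$$O\big(|I'|^{4/9}\min(1,1/N)^{5/9}\big).$$
Hence $\|z\|_\X$ is finite and depends continuously on the interval.

\begin{proposition}\label{small}
There is $\eta>0$, independent of $p$ and $\gamma$, such that the following holds for $\phi\in L^2$ with $\|\phi\|_B\le\eta$.
\begin{enumerate}
\item The equation $z=W(t-t_0)\phi-\mathcal D\tilde f_\gamma(z)$ has a solution $z\in C(\R,L^2)$, with $\|z\|_\X\lesssim\|\phi\|_B$. It is unique among solutions with small $\X$ norm. It is Lipschitz in $\phi$ for the $L^2$ norm, it scatters in $L^2$, and
\begin{equation}\label{env}
\|z_N\|_{V^{5/3}}\lesssim\sum_M\langle M:N\rangle^{1/10}\|\phi_M\|_2 .
\end{equation}
\item Let $\phi\in H^1$, and assume that $\gamma=0$ or $\gamma+\|\phi_x\|_2\le1$. Then $z$ is the $H^1$ solution of \eqref{E}, and $\|z_x(t)\|_2\lesssim\|\phi_x\|_2$. For $\gamma=0$, mass is conserved for all admissible $\phi\in L^2$.
\item Let $z$ be the solution for $\gamma=0$. Let $w\in L^\infty_tL^2$ satisfy $\|w\|_\X\le\eta$, $\sup_N\|w_N\|_V<\infty$, and $w=W(t-t_0)w(t_0)-\mathcal D\tilde f_\gamma(w)+\mathfrak e$. Then
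$$\sup_N\|w_N-z_N\|_V\lesssim\|w(t_0)-\phi\|_2+\|\mathfrak e\|_V+r(\gamma),$$
where $r$ depends only on $z$, $r(0)=0$, and $r(\gamma)\to0$ as $\gamma\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{nl}, the Duhamel map is a contraction on
$$\Big\{\|z\|_\X\le C\|\phi\|_B,\ \sum_N\|z_N\|_V^2\le C\|\phi\|_2^2\Big\}$$
for the distance $(\sum_N\|z_N-z_N'\|_V^2)^{1/2}$. The same lemma gives uniqueness, Lipschitz dependence, (3) and, by iteration, \eqref{env}. Functions of finite $\rho$-variation have limits at infinity, which gives scattering.

For (2), we run a continuity argument on the $H^1$ solution, using the observation above. Lemma \ref{nl} bounds its $\X$ norm. The energy and \eqref{gn} then bound $\|z_x\|_2$, and they keep $\|z\|_\infty<1$ when $\gamma>0$. Conservation of mass extends to $L^2$ data by approximating $\phi$ with $\phi_{\le N}$.
\end{proof}

We take $\delta\ll\eta$.

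\section{Rigidity of the dynamics and proof of Theorem \ref{T1}}
Let $[0,t^*)$ be the maximal interval on which $u\in\mathcal T_\gamma$. We show that (Collapse) occurs exactly when $\lambda(t)<\lambda_*$ for some $t<t^*$.

\subsection{The Exit and Soliton cases}
Suppose that $\lambda\ge\lambda_*$ on $[0,t^*)$. Then $u$ is bounded in $H^1$ on this interval. If $t^*<\infty$, then $t^*<T$, and we are in the (Exit) case.

If $t^*=\infty$, then $\lambda$ is bounded above by \eqref{L2}, so $s\to\infty$. Proposition \ref{flux} gives $n\in L^2_s$ and $n\to0$. By \eqref{beta}, $\int_0^s\kappa\ell$ converges. Since $\omega\le\sigma^2$, \eqref{e} gives $\kappa\le-c\sigma$. So this integral is a strictly monotone function of $\lambda(s)$, and $\lambda$ converges. Together with \eqref{mod}, this is the (Soliton) case.

\subsection{The collapse}\label{coll}
Suppose now that $\lambda$ goes below $\lambda_*$ before $t^*$. In Lemmas \ref{local} and \ref{right}, we choose $A$ so that
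$$e^{-\vartheta A/2}=\sigma^{100}.$$

\medskip\noindent{\bf Step 1: A good range of scales.}
For integers $1\le j\le\sigma^{-1/3}$, let $s_j^+$ be the first time at which $\lambda=\exp(-(j+1)\sigma^{-1/3})$. Let $s_j^-$ be the last earlier time at which $\lambda=\exp(-j\sigma^{-1/3})$. The intervals $I_j=[s_j^-,s_j^+]$ do not overlap, and $\lambda\ge\lambda_*$ up to their right endpoints. By Proposition \ref{flux}, there is an index $j$ such that
$$\int_{I_j}\Big(n^2+\int_{A/2}^{3A}\ep^2\Big)ds\lesssim A^3\sigma^{1/3}.$$
Since $|\ell|\lesssim1$, we have $|I_j|\gtrsim\sigma^{-1/3}$. Since $n^2$ is Lipschitz, it follows that $n\le\sigma^{1/13}$ on $I_j$.

On $I_j$, the left side of \eqref{en} is $O(\sigma^2)$. By \eqref{e}, we get
\begin{equation}\label{low}
\beta+Cn^2\gtrsim\sigma .
\end{equation}
Thus $n\gtrsim\sigma$ on $I_j$, and so $|I_j|\lesssim\sigma^{-2}$.

Set $s_2=s_j^+$ and $s_0=s_2-A^2\in I_j$. On $[s_0,s_2]$ we have $\lambda\le2\lambda(s_2)$. Integrating Lemma \ref{right} from $s_j^-$, we find on this interval
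\begin{equation}\label{I0}
\mathcal I\lesssim\exp(-\sigma^{-1/3})+\sigma^{-2}e^{-A/4}\lesssim\sigma^{-2}e^{-A/4}.
\end{equation}

\medskip\noindent{\bf Step 2: The bootstrap.}
Let $[s_2,s_1)$ be the maximal interval on which $\beta>\sigma^{40}$ and
\begin{equation}\label{boot}
u\in\mathcal T_\gamma,\qquad n\le\sigma^{1/14},\qquad\omega\le2\omega_*,\qquad\lambda\le2\lambda(s_2),\qquad\mathcal I\le e^{-A/8}.
\end{equation}
We already know that \eqref{boot} holds on $[s_0,s_2]$. We check below that $\beta(s_2)>\sigma^{40}$.

Under \eqref{boot}, the left side of \eqref{en} is $O(\sigma^2)$. Hence
\begin{equation}\label{grad}
\|\ep_y\|_2^2\lesssim n+\sigma,\qquad\|\ep\|_\infty\lesssim\sigma^{1/60}.
\end{equation}
So we may take $\nu=o(1)$ in \eqref{duh}. By Lemma \ref{right} and \eqref{gn},
\begin{equation}\label{tail}
\|\ep_y\|_{L^2(y>A)}+\|\ep\|_{L^\infty(y>A)}\lesssim e^{-A/40},\qquad\text{hence}\qquad\mathcal B\lesssim\sigma^{100}.
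\end{equation}

Fix $s\ge s_2$. Let $\N^*$ and $b^*$ be the suprema, over $s'\in[s_0,s]$, of $e^{-c(s-s')/2}\N(s')$ and $e^{-c(s-s')/2}|b(s')|$. We have $\N(s_0)\lesssim e^{\vartheta A}$ and $s-s_0\ge A^2$. So \eqref{duh}, \eqref{nb} and the bound on $b_s$ in \eqref{mod} give
$$\N^*\lesssim\nu(b^*+\N^*)+\sigma^{100},\qquad b^*\lesssim|b(s)|+\nu(b^*+\N^*)+\sigma^{100}.$$
Therefore $\N(s)\lesssim\nu|b(s)|+\sigma^{100}$, and $n\lesssim|\beta|+\sigma^{100}$.

At $s=s_2$, this and \eqref{low} give $\sigma\lesssim\beta(s_2)\lesssim\sigma^{1/13}$. On $[s_2,s_1)$, we deduce from \eqref{nb} and \eqref{mod} that
\begin{equation}\label{law}
\begin{gathered}
n+\|\chi\ep\|_\vartheta\lesssim\beta,\qquad|\ep-bP|_\loc+|\xi|=o(1)\beta,\\
b=(1+o(1))\beta/k_0,\qquad\ell=-(1+o(1))\beta/k_0 .
\end{gathered}
\end{equation}
In particular $\lambda$ decreases.

By \eqref{law} and \eqref{tail}, $\int_{A/2}^{3A}\ep^2\lesssim\beta^2$. So Lemma \ref{right} gives $\mathcal I_s\le-c\sigma^{40}\mathcal I+Ce^{-A/4}$. With \eqref{I0}, this improves the bound on $\mathcal I$.

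\medskip\noindent{\bf Step 3: The law of $\beta$.}
Let $D=\beta-e(\omega)$. By \eqref{kappa} and \eqref{beta},
$$D_s-(2-2\sigma)\ell D=-\ell\big[(\ep,Y_\omega)+2\beta\big]-\xi(\ep,\Q_\omega')+(N(\ep),\Q_\omega').$$
By \eqref{law} and \eqref{grad}, the right side equals
$$b^2\big[(P,\Lambda_0Q)+2k_0+10(Q^3P^2,Q')+o(1)\big],$$
which is $o(1)\beta^2$ by \eqref{P}.

Use $\tau=\log(\lambda(s_2)/\lambda)$ as the variable. Since $\beta\le|D|+C\sigma$, we get $dD/d\tau=-(2+o(1))D+o(1)\sigma$. Hence
\begin{equation}\label{D}
|\beta-e(\omega)|\le C\sigma^{1/13}e^{-\tau}+o(1)\sigma .
\end{equation}
This improves the bound on $n$.

Let $s_3$ be the time, if it exists, at which $\lambda=\sigma^{10}\lambda(s_2)$. Before $s_3$, we have $\omega\le\sigma^2$. After $s_3$, we have $\beta=e(\omega)+o(1)\sigma$, and then $\beta>0$ and \eqref{e} force $\omega\le(1+o(1))\omega_*$. This improves the bound on $\omega$.

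We also need to control the time spent at each scale. Let $c_0>0$ be a small constant. While $\omega\le(1-c_0)\omega_*$, \eqref{en} and \eqref{law} give $\beta\gtrsim\sigma$, so that $-\ell\gtrsim\sigma$. Afterwards $\beta\lesssim c_0\sigma$, and \eqref{beta} and \eqref{e} give
$$\beta_s=\ell(\kappa+O(\beta))\le-c\sigma\beta .$$
So this last stage lasts a time $O(\sigma^{-1}|\log\sigma|)$. Consequently, for $s'\in[s_2,s_1)$,
\begin{equation}\label{time}
\int_{s'}^{s_1}\Big(\frac{\lambda(s)}{\lambda(s')}\Big)^{1/2}ds\lesssim\frac{|\log\sigma|}\sigma .
\end{equation}

\medskip\noindent{\bf Step 4: The critical norm.}
We claim that on $[s_2,s_1)$,
\begin{equation}\label{Bes}
\|\ep\|_B\lesssim\delta_0^{1/2}.
\end{equation}
Before $s_3$, this follows from \eqref{L2} and \eqref{grad}. After $s_3$, we have $n+\|\ep_y\|_2^2\lesssim\sigma$. Lemma \ref{GN} then gives $\|\ep\|_p^p\lesssim\sigma^{3/4}$.

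Let $w=u-R_\lambda(\cdot-x(t))$, so that $\|w\|_B\approx\|\ep\|_B$. Fix $N$. As long as $N\lambda\ge\sigma^{1/3}$,
$$N^\sigma\|w_N\|_2\lesssim(N\lambda)^{\sigma-1}\|\ep_y\|_2\lesssim\sigma^{1/6}.$$
Once $N\lambda\le\sigma^{1/3}$, we use the equation
$$w_t+w_{xxx}=\lambda^{-3-\alpha}\Big[\ell Y_\omega+\xi\Q_\omega'-\big(f_\omega(\Q_\omega+\ep)-f_\omega(\Q_\omega)\big)_y\Big]\Big(\frac{x-x(t)}\lambda\Big).$$
Bernstein's inequality from $L^1$ to $L^2$ gives
$$\Big|\frac d{ds}N^\sigma\|w_N\|_2\Big|\lesssim(N\lambda)^{1/2}n+(N\lambda)^{3/2}\big(n+\|\ep\|_p^p\big)\lesssim\sigma(N\lambda)^{1/2}.$$
By \eqref{time}, the total variation of $N^\sigma\|w_N\|_2$ from then on is $O(\sigma^{1/6}|\log\sigma|)$. This proves \eqref{Bes}.

All the bounds in \eqref{boot} have now been improved. Hence either $s_1=\infty$ or $\beta(s_1)=\sigma^{40}$.

If $\gamma=0$, then $\beta\gtrsim\sigma$ throughout, so $s_1=\infty$. After $s_3$, \eqref{law} and \eqref{D} give
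$$\lambda^2\lambda_t=-(1+o(1))\frac{e(0)}{k_0}=-(1+o(1))b_*.$$
This is the blow-up law in Theorem \ref{T1}.

If $\gamma>0$, then $\omega\le2\omega_*$ bounds $\lambda$ from below, so $s_1<\infty$. By \eqref{D} and \eqref{e},
$$\omega_1:=\omega(s_1)=(1+o(1))\omega_*.$$
We denote by $t_1$ the corresponding time, and set $\lambda_1=\lambda(t_1)$.

\subsection{Escape of the soliton}\label{esc}
Let $\gamma>0$. We rescale and translate so that $t_1=0$, $\lambda_1=1$ and $x(t_1)=0$. The saturation parameter becomes $\omega_1$, and we write $f=f_{\omega_1}$. The new initial datum is $\Q_{\omega_1}+\ep_1$, where $\ep_1=\ep(s_1)$. Its energy is $O(\sigma^2)$.

\medskip\noindent{\bf Step 1: The background.}
Let $\chi_+=(1-\chi)\mathbf 1_{y>0}$, and let $z$ be the solution with $z(0)=\chi_+\ep_1$. By \eqref{law}, \eqref{tail}, \eqref{Bes} and Lemma \ref{GN},
$$\|\ep_1-z(0)\|_\vartheta\lesssim\sigma^{40},\qquad\|z(0)\|_B\lesssim\delta_0^{1/2},\qquad\|z_x(0)\|_2\lesssim e^{-A/40}\le\sigma^{5000}.$$
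Interpolating the last two bounds gives $\|z_N(0)\|_2\lesssim\sigma^{200}N^{-1/20}$ for all $N$. Proposition \ref{small} and \eqref{gn} then give
$$\|z_N\|_{V^{5/3}}\lesssim\sigma^{200}N^{-1/20},\qquad\|z_x(t)\|_2+\|z(t)\|_\infty\lesssim\sigma^{200}.$$
Along any curve with $x'\ge\frac12$, \eqref{kato} and Bernstein's inequality imply
\begin{align*}
\big\||\partial_xz_N|_\loc\big\|_{L^2_t}&\lesssim\min(N,1)\|z_N\|_{V^{5/3}},\\
\big\||z_N|_\loc\big\|_{L^4_t}&\lesssim\min(N^{1/4},1)\|z_N\|_{V^{5/3}}.
\end{align*}
Fix a smooth compactly supported function $\varrho$ of integral $1$, and set
$$a(t)=\int z(t,y+x(t))\varrho(y)\,dy,\qquad d(t)=|z_x|_\loc+a^2 .$$
Summing over $N$, we get
\begin{equation}\label{d}
\|d\|_{L^2_t}+\|d\|_{L^\infty_t}\lesssim\sigma^{200}.
\end{equation}
The weighted Poincar\'e inequality gives $|z-a|_\loc\lesssim d$. The equation of $z$ gives $|a_t|\lesssim(1+|x'|)d$. Note that only $a^2$, and not $a$, has been bounded in $L^2_t$.

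\medskip\noindent{\bf Step 2: A soliton on a constant background.}
For $\lambda$ near $1$, let $Z_\lambda$ be the even decaying solution of
$$\big(-\partial_y^2+\lambda^{-2}-f'(R_\lambda)\big)Z_\lambda=f'(R_\lambda),$$
and set $S=R_\lambda+aZ_\lambda$. By Taylor's formula, the function
$$\Psi=S''-\lambda^{-2}S+f(S+a)-f(a)$$
and its derivative are $O(a^2e^{-9|y|/10})$.

In this subsection we use a new decomposition, with $y=x-x(t)$:
$$u=S(y)+w,\qquad w=z+h(t,y),\qquad\pi_1(h)=\pi_2(h)=0 .$$
We write $\tilde h=w-a$, $\ell=\lambda_t/\lambda$, $\xi=x'-\lambda^{-2}$ and $b=\pi_3(h)$. The parameters $\lambda(t)$ and $x(t)$ are given by the implicit function theorem. Initially, $|\lambda-1|+\|h\|_\vartheta\lesssim\sigma^{40}$.

The function $h$ remains in $L^2_\vartheta$, and is continuous there. Indeed, $v=u-z$ solves $v_t+v_{xxx}+(\mathcal Vv)_x=0$, with $\mathcal V$ bounded and $\mathcal V_x\in L^1_\loc(L^\infty)$. So Kato's argument with truncated exponential weights applies.

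We work on the maximal interval $[0,t]$ on which
\begin{equation}\label{boot2}
|\lambda-1|+\|h\|_\vartheta\le\sigma^{10},\qquad\|w\|_\X\le\delta^2,\qquad\|w_x\|_2\le\sigma^{1/3}.
\end{equation}
There $\|w\|_\infty=o(1)$ by \eqref{gn}, and $|\tilde h|_\loc\lesssim\|h\|_\vartheta+d$. The function $w$ satisfies $w_t+(w_{xx}+f(w))_x=G$, where
\begin{equation}\label{G}
G=-S_t+\xi S_y-\partial_y\big[\Psi+f(S+w)-f(w)-f(S+a)+f(a)\big].
\end{equation}
The last four terms in the bracket add up to $(5Q^4+o(1)e^{-9|y|/10})\tilde h$. Also, $|f(w)-f(z)|=o(1)|h|$. Subtracting the equation of $z$, we get
$$h_t=(Lh)_y+\ell\Lambda_0Q+\xi Q'+g,\qquad\|g\|_{H^{-1}_\vartheta}\lesssim o(1)\big(\|h\|_\vartheta+|\ell|+|\xi|\big)+d .$$
Applying $\pi_1$ and $\pi_2$ gives
\begin{equation}\label{mod2}
|\ell+b|+|\xi|\lesssim\|\Pi h\|_\vartheta+o(1)\|h\|_\vartheta+d .
\end{equation}
In particular $x'\ge\frac12$, so \eqref{d} applies. By Lemma \ref{lin}, for $r\in\{2,\infty\}$,
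\begin{equation}\label{Pih}
\|\Pi h\|_{L^r_tL^2_\vartheta}\lesssim\sigma^{40}+o(1)\|h\|_{L^r_tL^2_\vartheta}.
\end{equation}

\medskip\noindent{\bf Step 3: The balance of mass.}
We now set
$$\mathfrak m(\lambda,a)=\tfrac12\|S\|_2^2,\qquad\beta=(\tilde h,S),\qquad\mu=\mathfrak m+\beta=(u-a,S)-\tfrac12\|S\|_2^2 .$$
In the moving frame,
$$\mu_t=(u_{yy}+f(u)-x'u,S_y)-a_t\int S+(\tilde h,S_t).$$
Expand $u=(S+a)+\tilde h$ in the first term. The term of order zero vanishes by parity. The linear term is $(\tilde h,\Psi_y-\xi S_y)$, and the remainder is $O(|\tilde h|_\loc^2)$. Hence
\begin{equation}\label{mu}
\mu_t+a_t\int S=O\big(\|h\|_\vartheta^2+d^2\big).
\end{equation}

By \eqref{kappa} and \eqref{e}, $\tilde\kappa:=-\lambda\partial_\lambda\mathfrak m$ is positive and comparable to $\sigma$ whenever $|\lambda-1|\le\sigma^2$ and $|a|\le\sigma^5$. From \eqref{mu}, $\beta_t=\tilde\kappa\ell+O(d+\|h\|_\vartheta^2)$. Moreover, $\beta=k_0b+o(1)\|h\|_\vartheta+O(d)$. With \eqref{mod2} and \eqref{boot2}, this gives
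$$\Big|\beta_t+\frac{\tilde\kappa}{k_0}\beta\Big|\lesssim\sigma\big(\|\Pi h\|_\vartheta+o(1)\|h\|_\vartheta\big)+d .$$
Integrating, we obtain for $r\in\{2,\infty\}$
$$\|\beta\|_{L^r_t}\lesssim\sigma^{39}+\|\Pi h\|_{L^r_tL^2_\vartheta}+o(1)\|h\|_{L^r_tL^2_\vartheta}.$$
Since $\|h\|_\vartheta\lesssim|\beta|+\|\Pi h\|_\vartheta+d$, we conclude from \eqref{Pih} that
\begin{equation}\label{h}
\big\|\,\|h\|_\vartheta+|\beta|+|\ell|+|\xi|\,\big\|_{L^2_t\cap L^\infty_t}\lesssim\sigma^{39}.
\end{equation}

\medskip\noindent{\bf Step 4: An adiabatic invariant.}
The bound $\ell\in L^2_t$ does not control $\lambda$, so we return to \eqref{mu}. Since $\tilde\kappa\approx\sigma$, we may use $(\mathfrak m,a)$ as coordinates instead of $(\lambda,a)$, and write $\int S=\Gamma(\mathfrak m,a)$. On the rectangle
$$|\mathfrak m-\mathfrak m(1,0)|\le\sigma^4,\qquad|a|\le\sigma^5,$$
we have $|\Gamma|\lesssim1$ and $|\partial_1\Gamma|\lesssim\sigma^{-1}$.

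On the rectangle of half this size, solve
$$\partial_a\Phi(\mu,a)=\Gamma(\mu,a)\partial_\mu\Phi(\mu,a),\qquad\Phi(\mu,0)=\mu,$$
by characteristics. Then $\Phi=\mu+O(|a|)$ and $\partial_\mu\Phi\approx1$. Under \eqref{boot2}, the point $(\mu(t),a(t))$ stays in this rectangle. By \eqref{mu},
$$\Big|\frac d{dt}\Phi(\mu,a)\Big|\lesssim|\Gamma(\mu,a)-\Gamma(\mathfrak m,a)|\,|a_t|+\|h\|_\vartheta^2+d^2\lesssim\frac{\|h\|_\vartheta^2+d^2}\sigma .$$
By \eqref{d} and \eqref{h}, the total variation of $\Phi$ is $O(\sigma^{77})$. Therefore $|\mathfrak m-\mathfrak m(1,0)|\lesssim\sigma^{39}$, and $|\lambda-1|\lesssim\sigma^{38}$.

\medskip\noindent{\bf Step 5: The unweighted norms.}
We have
$$E_{\omega_1}(u)=E_{\omega_1}(S)+E_{\omega_1}(w)+O(|w|_\loc).$$
Hence $E_{\omega_1}(w)\lesssim\sigma$, and \eqref{gn} gives $\|w_x\|_2\lesssim\sigma^{1/2}$.

Let $\mathfrak e=\int_0^tW(t-t')G\,dt'$. By \eqref{G}, \eqref{d}, \eqref{h} and \eqref{dual}, $\|\mathfrak e\|_{V^2}\lesssim\sigma^{39}$. Since $f(w)=\tilde f_{\omega_1}(w)$, Lemma \ref{nl} gives
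$$\|w_N\|_{V^2}\lesssim N^{-\sigma}(\delta_0^{1/2}+\delta^{2p})+\sigma^{39}.$$
For $N\le1$, this yields $N^\sigma\|w_N\|_V\lesssim\delta^4$. For $N\ge1$, we interpolate with $\|w_N\|_{L^\infty_tL^2}\lesssim\sigma^{1/2}/N$, and get $\|w_N\|_V\lesssim(\sigma^{1/2}/N)^{1/9}$. Thus $\|w\|_\X\lesssim\delta^4$.

All the bounds in \eqref{boot2} are improved, so they hold for all $t\ge0$. In particular, $u$ stays in the tube.

The function $\tilde h$ is bounded in $L^\infty\cap\dot H^1$ and is Lipschitz in time with values in $H^{-2}_\loc$. Since $|\tilde h|_\loc\in L^2_t$, it follows that $|\tilde h|_\loc\to0$. Similarly, $a\to0$. As $\Phi$ converges, $\lambda(t)$ converges to a limit $1+O(\sigma^{38})$. The parameters in \eqref{dec} differ from the present ones by $O(|a|+|\tilde h|_\loc)$. So $u$ converges to a soliton, and in the original variables $\gamma\lambda_\infty^{-m}=(1+o(1))\omega_*$.

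We record what we have proved, in the original variables. For $t\ge t_1$,
\begin{equation}\label{record}
\begin{gathered}
w=W(t-t_1)w(t_1)-\mathcal D\tilde f_\gamma(w)+\mathfrak e,\\
\|w\|_\X\lesssim\delta^4,\qquad\|u-w\|_{L^\infty_tL^2}+\|\mathfrak e\|_V\lesssim\lambda_1^\sigma,\qquad\lambda_1\approx(\gamma/\sigma)^{1/m}.
\end{gathered}
\end{equation}

\subsection{Nonemptiness and stability}
The three regimes exclude one another, since $\gamma\lambda_*^{-m}\le\sigma^2\ll\omega_*$. The criterion for (Collapse) is an open condition on $(u_0,\gamma)$, by continuity of the flow.

Let $\gamma=0$ and $E_0(u_0)\le0$, and suppose that $\lambda\ge\lambda_*$ on $[0,t^*)$. Combining \eqref{L2} and \eqref{en} gives
$$|\beta|\lesssim\delta_0+\|\ep\|_{H^1}^2,\qquad(L\ep,\ep)\le C\delta_0+C\delta\|\ep\|_{H^1}^2 .$$
By \eqref{orth}, the three scalar products in Lemma \ref{known}(3) are $O(|\beta|+\sigma\|\ep\|_2)$. Hence $\|\ep\|_{H^1}^2\lesssim\delta_0$, which excludes (Exit). In the (Soliton) case we would have $n\to0$, which contradicts \eqref{en} because $e(0)>0$. So we are in the (Collapse) case.

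This applies to $u_0=(1+c\delta_0)\Q_0$. After decreasing $\gamma_0$, this datum is in the (Collapse) regime for all $\gamma<\gamma_0$. The datum $\Q_\gamma$ is in the (Soliton) regime.

Finally, in both the (Soliton) and the (Collapse) regimes, there is a time at which $\lambda\ge\lambda_*$ and $n=o(1)$. Then \eqref{mass} gives $M(u_0)\ge\|\Q_0\|_2^2-o(1)$. So $(1-c\delta_0)\Q_0$ is in the (Exit) regime. This completes the proof of Theorem \ref{T1}.\qed

\section{Proof of Theorem \ref{T2}}
From now on $p$ is fixed. For $\gamma=0$, we set $t_1=T$.

Consider any solution in the (Collapse) regime, and a time $t'<t_1$ with $\lambda(t')<\lambda_*$. Then $t'$ lies in the interval $[s_2,s_1)$ of Section \ref{coll}, where $\|f_\gamma(u)\|_1\lesssim\lambda^{-1-\alpha}$. By \eqref{time},
\begin{equation}\label{short}
t_1-t'\lesssim_p\lambda(t')^3,\qquad\int_{t'}^{t_1}\|f_\gamma(u)\|_1\,dt\lesssim_p\lambda(t')^{3/2+\sigma}.
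\end{equation}
The equation and Bernstein's inequality then give
\begin{equation}\label{frozen}
\|u_N(t)-u_N(t')\|_2\lesssim_{p,N}\lambda(t')^{3/2},\qquad t'\le t<t_1 .
\end{equation}
The same bound holds for $u_{\le N}$. These constants are independent of $u_0$ and $\gamma$.

\subsection{Construction of the continuation}
Let $u_0\in\mathcal C$ and $\gamma=0$. By \eqref{frozen}, $u_{\le N}(t)$ converges as $t\to T$. Since $\|u(t)\|_B\lesssim1$ and $\sigma>0$, the high frequencies are uniformly small in $L^2$. So $u(t)\to u^*$ in $L^2$, and $M(u^*)=M(u_0)$.

We have $\|R_{\lambda(t)}\|_2\to0$. Hence \eqref{Bes} gives $\|u^*\|_B\lesssim\delta^4$, and Proposition \ref{small} defines $\ue$ on $[T,\infty)$.

The function $\ue$ is continuous in $L^2$, also at $T$. By \eqref{short} and Lemma \ref{nl}, $f_0(\ue)$ is locally integrable across $t=T$. So $\ue$ is a distributional solution on $(0,\infty)\times\R$. Conservation of mass and scattering come from Proposition \ref{small}. This proves (1).

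By \eqref{env}, $\sum_N\sup_{t\ge T}\|(\ue)_N(t)\|_2^2<\infty$. Together with continuity on $[0,T]$ and scattering, this has two consequences. The high and low frequency tails of $\ue(t)$ are small in $L^2$, uniformly in $t\ge0$. Also, $\ue$ is uniformly continuous with values in $L^2$.

\subsection{Convergence}
Let $u_0^j\to u_0$ in $H^1$ and $\gamma_j\to0$, with $\gamma_j\ge0$. For large $j$, the pair $(u_0^j,\gamma_j)$ is in the (Collapse) regime. Let $u^j$ be the corresponding solution, extended as above if $\gamma_j=0$, and let $t_1^j$ be its time $t_1$. Both claims in (2) follow if we prove that $u^j\to\ue$ in $L^\infty_tL^2$.

Fix $t'<T$ with $\lambda(t')<\lambda_*$. Then $u^j\to u$ in $C([0,t'],H^1)$, and $\lambda^j(t')\to\lambda(t')$. Moreover $t'<t_1^j$ for large $j$, because for $\gamma_j>0$ the scale stays comparable to $\lambda_1^j\to0$ after $t_1^j$. So \eqref{short} and \eqref{frozen} apply to $u^j$. Letting $j\to\infty$ and then $t'\to T$, we obtain
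$$t_1^j\to T,\qquad\sup_{t\le t_1^j}\|(u^j-\ue)_N(t)\|_2\to0\quad\text{for each }N .$$
Since $M(u^j)\to M(u^*)$, it follows that $u^j(t_1^j)\to u^*$ in $L^2$.

For $t\ge t_1^j$ we use \eqref{record}. If $\gamma_j=0$, it holds with $w=u^j$, $\mathfrak e=0$ and $\lambda_1=0$. Since $\lambda_1^j\to0$, we can apply Proposition \ref{small}(3) to $w^j(t_1^j+\cdot)$ and $\ue(T+\cdot)$. Using the uniform continuity of $\ue$, we get
$$\sup_{t\ge0}\|(u^j-\ue)_N(t)\|_2\to0\quad\text{for each }N .$$
Finally,
$$\|u^j-\ue\|_2^2=M(u_0^j)-M(u_0)-2(u^j-\ue,\ue).$$
The right side tends to $0$ uniformly in $t$, because the frequency tails of $\ue$ are uniformly small. This proves (2).

\subsection{Loss of regularity and of energy}
Let $\gamma=0$. Since $\|u\|_B\lesssim1$, Bernstein's inequality gives
$$\Big|\frac d{dt}\|u_{\le N}\|_2^2\Big|\lesssim N^{3/2-\sigma}\|f_0(u)\|_1 .$$
By \eqref{dec}, the mass of $u(t)$ at frequencies larger than $1/\lambda(t)$ is at least $c\lambda(t)^{2\sigma}$.

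For large $N$, choose $t$ such that $N\lambda(t)=c_p$, where $c_p$ is a small constant depending on $p$. By \eqref{short},
$$M(u^*)-\|u^*_{\le N}\|_2^2\ge\lambda(t)^{2\sigma}\big(c-C_pc_p^{3/2-\sigma}\big)\gtrsim_pN^{-2\sigma}.$$
If $u^*$ were in $H^\sigma$, the left side multiplied by $N^{2\sigma}$ would tend to $0$. Hence $u^*\notin H^\sigma$.

Now apply \eqref{env} with initial time $t_0\ge T$. Since $\sigma<\frac1{10}$, it shows that $\ue(t_0)\in H^\sigma$ would imply $u^*\in H^\sigma$. So $\ue(t_0)\notin H^\sigma$. Letting $t_0\to\infty$, the same argument shows that the scattering state $u_+=\lim_{t\to\infty}W(-t)\ue(t)$ is not in $H^\sigma$. By (2) and weak compactness, $\|u_\gamma(t)\|_{H^1}\to\infty$ for each $t\ge T$.

It remains to consider the soliton. Its mass is comparable to $(\gamma/\sigma)^{2\sigma/m}$, which tends to $0$. Let $v_\gamma(t)=u_\gamma(t)-R_{\lambda(t)}(\cdot-x(t))$. Letting $t\to\infty$ in \eqref{en}, we obtain
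$$E_\gamma(u_0)-E_\gamma(R_{\lambda_\infty})\ge\tfrac13\limsup_{t\to\infty}\|\partial_xv_\gamma(t)\|_2^2 .$$
By (2), $\limsup_{t\to\infty}\|W(-t)v_\gamma(t)-u_+\|_2\to0$ as $\gamma\to0$. Suppose that $E_\gamma(R_{\lambda_\infty})$ were bounded below along a sequence $\gamma\to0$. Then $u_+$ would be an $L^2$ limit of a bounded sequence in $H^1$, and so $u_+\in H^1$. This contradiction proves (3), and completes the proof of Theorem \ref{T2}.\qed

\end{document}
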